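\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\epsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sx}{\mathsf{x}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title[Instantons on collapsing K3 surfaces]{Smooth compactness of anti-self-dual connections on collapsing elliptic K3 surfaces}
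\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an elliptic K3 surface, equipped with Ricci-flat metrics that collapse its fibers. We prove that every sequence of anti-self-dual connections on a fixed principal bundle over $M$ has a subsequence that converges smoothly, modulo gauge, away from finitely many fibers. The structure group is any compact Lie group, and nothing is assumed about the spectral covers, the singular fibers, projectivity, or the existence of a section. The limit is the Fourier--Mukai transform of a solution of Hitchin's equations on the reduced limiting spectral curve, and this solution need not be flat. We also compute the limiting energy measure over the smooth fibers. This removes the non-degeneracy hypotheses from a theorem of Datar, Jacob and Zhang on a conjecture of Fukaya.
\end{abstract}

\maketitle

\section{Introduction}

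When the fibers of a fibered four-manifold shrink, anti-self-dual connections are expected to become flat along the fibers and to trace out a holomorphic curve in a moduli space of flat connections. Dostoglou and Salamon \cite{DS} established this picture in their work on the Atiyah--Floer conjecture, in a setting where the flat connections on the fibers are irreducible. For torus fibers and the group $SU(n)$, every flat connection is reducible, and their analysis does not apply.

Torus fibers are the ones that arise in mirror symmetry \cite{SYZ}. Fukaya \cite[Conjecture 5.5]{Fuk} proposed that adiabatic limits of instantons on a collapsing Calabi--Yau manifold should produce special Lagrangian cycles in the mirror. For rank two bundles on a flat four-torus, Nishinou \cite{Nis} obtained smooth convergence away from a countable set of fibers with finitely many accumulation points. On a product of elliptic curves, Fu \cite{Fu} and Fu--Zhang \cite{FZ} gave exponentially accurate approximations for rank two bundles built from a smooth double spectral cover.

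Let $f:M\to N\cong\mathbb{CP}^1$ be an elliptic K3 surface with fiber class $l$, let $\alpha$ be a K\"ahler class, and let $\omega_t$ be the Ricci-flat metric in the class $t\alpha+l$. As $t\to0$ these metrics collapse the fibers \cite{GW,To,GTZ,HT}. Let $\Xi_k$ be anti-self-dual connections with respect to $\omega_{t_k}$, where $t_k\to0$. Datar and Jacob \cite{DJ} proved convergence on a generic fiber when the underlying holomorphic bundle is fixed. The strongest earlier result known to us is due to Datar, Jacob and Zhang \cite[Theorems 3.1 and 3.2]{DJZ}. They assume that $M$ is projective, has a section, and has only fibers of types $I_1$ and $II$. They also assume that the holomorphic bundles are regular and semistable on the generic fiber, and that the horizontal part of the limiting spectral cover is reduced. They conclude that a subsequence converges in $L^p_1$, away from finitely many fibers, to the Fourier--Mukai transform of a flat line bundle on the spectral curve.

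Theorem \ref{thm-main} below removes all of these hypotheses, allows any compact structure group, and gives convergence in $C^\infty$. The exceptional fibers are read off from the spectral covers, and their number is bounded in terms of $M$ and the topology of the bundle. Theorem \ref{thm-limit} identifies the limit. A component of the limiting spectral curve of multiplicity $m$ carries a rank $m$ solution of Hitchin's equations with meromorphic spectral data, and the limit is the Fourier--Mukai transform of its unitary connection. Flatness can fail when $m>1$, as the Levi-Civita connection shows. The appearance of Hitchin's equations on multiple curves in a K3 surface agrees with \cite{BSV,DEL}. Finally, Theorem \ref{thm-energy} shows that the energy concentrating on a smooth fiber equals the multiplicity of that fiber in the limiting spectral cover. This addresses a question raised in \cite[Section 3.2]{DJZ}.

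The difficulty in the non-reduced case is that sheets of the spectral covers may approach one another at several different rates. The Poincar\'e inequality for the fiberwise curvature, on which \cite{DJZ} rests, requires the sheets to stay apart. We instead regard an instanton as a Higgs bundle of infinite rank over the base and use Simpson's main estimate \cite{Si}. This point of view comes from Mochizuki's work on doubly periodic instantons \cite{Mo1}. For rays of Higgs bundles of finite rank, the corresponding estimates are due to Mochizuki \cite{Mo2} and, without a genericity assumption, to Sagman and Smillie \cite{SS}. Two further ingredients let us treat arbitrary sequences. The first is a Harnack inequality for the distance between two sheets, which comes from a global bound on the degree of the spectral cover. It assigns a single rate to each pair of sheets. The second is an induction that splits the bundle one rate at a time, with errors small enough to be carried to the next rate.

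Section 2 collects the background and proves a normal form for connections on a small torus. Section 3 states the main theorems and discusses mirror symmetry. Section 4 reduces Theorem \ref{thm-main} to two propositions. The first, the Harnack inequality, is proved in Section 5. The second follows from a curvature estimate in Section 6 and a splitting result in Section 7. Sections 8 and 9 prove Theorems \ref{thm-limit} and \ref{thm-energy}. The appendix derives the form of the collapsing metrics that we use.

\section{Preliminaries}

Throughout, $M$ is a K3 surface and $f:M\to N\cong\mathbb{CP}^1$ is a holomorphic fibration with generic fiber of genus one. Let $S_N$ be its set of critical values, which is finite and non-empty, and put $N_0=N\setminus S_N$. We write $M_w=f^{-1}(w)$ and $M_U=f^{-1}(U)$. The letters $C$ and $c$ denote positive constants independent of $k$. The notation $O(\rho^{-\infty})$ means $O(\rho^{-j})$ for every $j$, and $O(\ep^\infty)$ is defined similarly.

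\subsection{Collapsing of Ricci-flat metrics}

Scale the K\"ahler class so that $\alpha\cdot l=1$, and the holomorphic two-form so that $\int_M\Omega\wedge\overline\Omega=4$. Put
\[
c_t=1+\tfrac12t\alpha^2,\qquad \ep=(t/c_t)^{1/2}.
\]
Over a small disc $U\subset\subset N_0$, a holomorphic section gives an isomorphism $M_U\cong(U\times\C)/(\Z+\tau(w)\Z)$. We choose the coordinate $w=x_1+\ii x_2$ so that $\Omega=dw\wedge dz$, and write
\[
z=y_1+\tau y_2,\qquad Y_j=\ep y_j,\qquad T_\ep=\R^2/\ep\Z^2 .
\]
Thus $M_U=U\times T_\ep$. On the cover $U\times\R^2$, with coordinates $(x,Y)$, neither the complex structure nor the semi-flat form
\[
\omega^{SF}=dY_1\wedge dY_2+\im\tau\,dx_1\wedge dx_2
\]
depends on $\ep$. Translations in $Y$ preserve both.

\begin{prop}\label{metric}
Near each point of $N_0$, the section can be chosen, independently of $t$, so that $c_t^{-1}\omega_t=\omega^{SF}+O(\ep^\infty)$ in every $C^\ell$ norm.
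\end{prop}

This is essentially contained in \cite{GTZ,HT} and \cite[Appendix A]{DJZ}; see the appendix below. We only use charts of this kind. The form $\im\tau\,dx_1\wedge dx_2=\frac14f_*(\Omega\wedge\overline\Omega)$ is globally defined on $N_0$, so Proposition \ref{metric} shows that $dy_1\wedge dy_2$ is globally defined on $M_{N_0}$. Hence the coordinates $y$ of two charts differ by a locally constant element of $SL_2(\Z)\ltimes\R^2$.

\subsection{Anti-self-dual connections}

A unitary connection on $M$ with curvature $F$ is anti-self-dual for $\omega_t$ if and only if $F^{0,2}=0$ and $F\wedge\omega_t=0$. In that case $\tr(F\wedge F)$ is its energy density.

In a chart, norms are Euclidean norms in the coordinates $(x,Y)$ unless stated otherwise. We write $\nabla^\ell$ for iterated covariant derivatives along these coordinates, and $\Lambda$ for contraction with $\omega^{SF}$. The bundle $T^{0,1}$ is spanned by the commuting vector fields $\partial_{\bar w}$, taken at fixed $Y$, and $X=\tau\partial_{Y_1}-\partial_{Y_2}$. The tensor $X\otimes dw$ does not depend on the chart. We put
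\[
\cD=\nabla_X=\tau\nabla_{Y_1}-\nabla_{Y_2}.
\]
The equation $F^{0,2}=0$ says that $[\nabla_{\bar w},\cD]=0$.

Consider a connection $B+\Psi_1dY_1+\Psi_2dY_2$ whose coefficients do not depend on $Y$, where $B$ is a connection over $U$. Then $\cD=X+\Phi$ with $\Phi=\tau\Psi_1-\Psi_2$, and $[\Phi,\Phi^*]=2\ii\im\tau\,[\Psi_1,\Psi_2]$. So the connection is anti-self-dual for $\omega^{SF}$ exactly when $\theta=\frac12\Phi\,dw$ solves Hitchin's equations \cite{Hit}
\begin{equation}\label{hitchin}
\bar\partial_B\theta=0,\qquad F_B+[\theta,\theta^*]=0 .
\end{equation}
With $\Delta=\partial_{x_1}^2+\partial_{x_2}^2$, these equations imply
\begin{equation}\label{bochner}
\Delta|\Phi|^2=4|\nabla_w\Phi|^2+|[\Phi,\Phi^*]|^2 .
\end{equation}

For a function $q=\check y_1+\tau\check y_2$ on $U$, with $\check y_j$ real, let $L_q$ be the trivial line bundle with connection form
\[
A_q=2\pi\ii(\check y_2\,dy_1-\check y_1\,dy_2).
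\]
On $L_q$ we have $\cD=X+2\pi\ii q/\ep$. The curvature $dA_q$ has only mixed components, and
\begin{equation}\label{abelian}
\frac1{8\pi^2}\,dA_q\wedge dA_q=d\check y_1\wedge d\check y_2\wedge dy_1\wedge dy_2 .
\end{equation}
If $q$ is holomorphic, then $L_q$ is anti-self-dual for $\omega^{SF}$.

We use the following standard interior estimate, which also holds with $c_t^{-1}\omega_t$ in place of $\omega^{SF}$.

\begin{lem}\label{regularity}
Suppose that on a ball of radius $r\le1$ in $U\times\R^2$ we have $F^{0,2}=0$, $|F|\le Cr^{-2}$, and $|\nabla^\ell\Lambda F|\le C_\ell r^{-2-\ell}$ for all $\ell$. Then on the ball of radius $r/2$ we have $|\nabla^\ell F|\le C'_\ell r^{-2-\ell}$, and the connection form $A$ in radial gauge satisfies $|\partial^\ell A|\le C'_\ell r^{-1-\ell}$.
\end{lem}

Indeed, rescale to $r=1$ and pass to Uhlenbeck's Coulomb gauge \cite{U} on smaller balls. The hypotheses control $F^+$ and its covariant derivatives, so one can bootstrap the elliptic system $d^*A=0$, $d^+A=F^+-(A\wedge A)^+$. In radial gauge, $A$ is an explicit integral of $F$.

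\subsection{Gauge theory on elliptic curves}\label{fibers}

We now work on a single fiber $T_\ep$, with $\tau$ in a compact subset of the upper half-plane. The eigenvalues of $X$ form the lattice
\[
\Gamma_\ep=2\pi\ii\,\ep^{-1}(\Z+\tau\Z).
\]
We will use Henrici's inequality \cite{Hen}: if an $n\times n$ matrix $\varphi$ is upper triangular in a unitary basis, with strictly upper triangular part $\varphi_+$, then
\begin{equation}\label{henrici}
|\varphi_+|^2\le C_n|[\varphi,\varphi^*]| .
\end{equation}
Related normal forms to the one below appear in \cite{Nis,Mo1}.

\begin{lem}\label{normal}
There are $\delta_0,C>0$ such that the following hold for a unitary connection of rank $n$ on $T_\ep$.
\begin{itemize}
\item[i)] Suppose that in some frame $\cD=X+\varphi_0+b$, where $\varphi_0$ is constant, $|b|\le\eta$, and $\ep(|\varphi_0|+\eta)\le\delta_0$. Then after a change of frame $g$ with $|g-1|\le C\ep\eta$, we have $\cD=X+\varphi$, where $\varphi$ is constant and $|\varphi-\varphi_0|\le C\eta$.
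\item[ii)] Suppose that $|F|\le K$ and $\ep^2K\le\delta_0$. Then there is a frame $e$ with $|e^*e-1|\le C\ep^2K$ in which $\cD=X+\varphi$, where $\varphi$ is constant and $|[\varphi,\varphi^*]|\le CK$.
\item[iii)] Suppose moreover that the spectrum of $\cD$ lies within distance $\rho$ of $\Gamma_\ep$. Then the holonomies along the two coordinate circles through any point are within $C\ep(\rho+\sqrt K)$ of the identity.
\end{itemize}
\end{lem}

\begin{proof}
By scaling we may take $\ep=1$. Write $\varphi_0=\tau a_1-a_2$ with $a_1,a_2$ skew-Hermitian. We prove i) under the weaker assumption that $\eta$ is small and
\begin{equation}\label{gap}
\begin{gathered}
\text{the spectrum of each $-\ii a_j$ lies in a subinterval}\\
\text{of $[-2\pi,2\pi]$ of length $2\pi(1-1/n)$.}
\end{gathered}
\end{equation}
The numerical range of $\ad\varphi_0$ then lies in the parallelogram
\[
\{\ii(\tau s_1-s_2):|s_j|\le2\pi(1-1/n)\},
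\]
which has positive distance from $\Gamma_1\setminus\{0\}$. By Fourier series, $X+\ad\varphi_0$ is injective on matrix-valued functions of mean zero. It is therefore an isomorphism $L^4_1\to L^4$ on such functions. Its inverse is uniformly bounded, because $(\tau,a_1,a_2)$ ranges over a compact set.

Let $\langle\cdot\rangle$ denote the mean. We look for $g=1+h$ with $\langle h\rangle=0$, and put $\varphi=\varphi_0+\langle bg\rangle$. The equation $(X+\varphi_0+b)g=g\varphi$ becomes
\[
(X+\ad\varphi_0)h=-bg+\langle bg\rangle+h\langle bg\rangle .
\]
The contraction principle in $L^4_1\subset C^0$ gives a solution with $|h|\le C\eta$, and it is smooth by elliptic regularity. This proves i).

For ii), pull back to $\R^2$, and let $s$ be the radial gauge frame on $[-3,3]^2$ centered at an arbitrary point, taken as the origin. Then $|\nabla s|\le CK$. Write $s(Y+\mathbf e_j)=s(Y)g_j(Y)$. We have $|dg_j|\le CK$, and $h_j=g_j(0)$ is the holonomy along the $j$-th circle. The cocycle relation for $g_1$ and $g_2$ gives $|[h_1,h_2]|\le CK$.

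The eigenvalues of $h_j$ omit an open arc of length $2\pi/n$. Cutting the logarithm in the middle of this arc, we get $h_j=e^{-a_j}$ with \eqref{gap} and $|[a_1,a_2]|\le CK$. The frame $s'=s\,e^{Y_1a_1+Y_2a_2}$ satisfies
\[
s'(Y+\mathbf e_j)=s'(Y)+O(K),\qquad \nabla s'=s'(a_1dY_1+a_2dY_2)+O(K).
\]
Choose $\chi$ supported in $(-1,1)^2$ with $\sum_{m\in\Z^2}\chi(Y+m)=1$. Then $\sum_m(\chi s')(Y+m)$ is a frame on the torus, unitary up to $O(K)$, in which $\cD=X+\varphi_0+O(K)$. Since $|[\varphi_0,\varphi_0^*]|\le CK$, the first part of the proof gives ii).

For iii), we may assume that $\rho+\sqrt K$ is small. The eigenvalues of $\varphi$ lie within $CK$ of the numerical range of $\varphi_0$. By \eqref{gap}, their differences stay a definite distance from $\Gamma_1\setminus\{0\}$. So they all lie within $\rho$ of one lattice point $2\pi\ii(\tau m_1-m_2)$. By \eqref{henrici}, $\varphi$ and $\varphi_0$ are within $C(\rho+\sqrt K)$ of this scalar. Hence $|a_j-2\pi\ii m_j|\le C(\rho+\sqrt K)$, which gives iii).
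\end{proof}

In case ii) the spectrum of $\cD$ is $\operatorname{spec}\varphi+\Gamma_\ep$. The holomorphic bundle is an iterated extension of the line bundles $L_{q_j}$, where $2\pi\ii q_j/\ep$ are the eigenvalues of $\varphi$. In particular it is semistable of degree zero.

Now let $V$ be a bundle over $U\times T_\ep$ with $F^{0,2}=0$, such that ii) applies on each fiber. Suppose that holomorphic functions $\lambda_1,\dots,\lambda_n$ on $U$ represent the spectrum modulo $\Gamma_\ep$, with multiplicities, and that any two are congruent only where they are equal. The corresponding generalized eigenspaces of $\cD$ span an $n$-dimensional space $\mathcal E_w$ of sections over $M_w$. The Riesz projection onto $\mathcal E_w$ is smooth in $w$ and commutes with $\nabla_{\bar w}$. So $\mathcal E$ is a holomorphic bundle on $U$, and $\varphi=\cD|_{\mathcal E}$ is holomorphic. By ii), evaluation $f^*\mathcal E\to V$ is an isomorphism, under which $\cD=X+\varphi$.

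We may thus regard $\varphi$ as a holomorphic endomorphism of $V$. If the $\lambda_j$ are divided into groups that never meet, the spectral projections of $\varphi$ split $V$ holomorphically. The summands do not depend on the choice of representatives. Shifting one group by an element of $\Gamma_\ep$ adds that element to $\varphi$ on its summand.

\subsection{Spectral covers}\label{covers}

Let $\check f:J\to N$ be the Jacobian fibration of $f$, with zero section $\sigma$ and fibers $J_w$. It is a projective surface, and we fix a very ample class on it to measure degrees. Since $f$ has no multiple fibers, it has a section near every point of $N$, and such a section identifies $M$ with $J$ locally over $N$ \cite[Chapter V]{BHPV}. In a chart, $q\mapsto L_q$ identifies $J_U$ with $(U\times\C)/(\Z+\tau\Z)$. The form
\[
\beta=d\check y_1\wedge d\check y_2
\]
is a globally defined semipositive $(1,1)$-form on $J_{N_0}$, with area one on each fiber.

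Fix an affine coordinate $\zeta$ on $N$ with pole in $S_N$. By the local identifications with $M$, the form $dw\wedge dq$ extends to a nowhere vanishing holomorphic two-form on $J$. Take a Weierstrass model in which this form is $d\zeta\wedge d\sx/\mathsf y$. Then the rational function $\sx$ on $J$ is given in each chart by
\begin{equation}\label{weier}
\sx=(d\zeta/dw)^2\,\wp(q;\tau).
\end{equation}

Let $W$ be a holomorphic bundle of rank $r$ on $M$ with $c_1(W)=0$, and suppose that it is semistable on some smooth fiber. Locally on $J_{N_0}$, the cohomology groups $H^*(M_w,W\otimes L_q^{-1})$ are computed by a square matrix of holomorphic functions. The determinants of these matrices define an effective divisor on $J_{N_0}$, supported where the cohomology is non-zero. Its vertical components lie over the points where $W|_{M_w}$ is unstable. Over any other point it cuts out $q_1+\dots+q_r$, where the $L_{q_j}$ are the Jordan--H\"older factors of $W|_{M_w}$.

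The closure of this divisor in $J$ is the \emph{spectral cover} $D(W)$. We show in Section 5 that it is algebraic. Its horizontal part is the cover of Friedman, Morgan and Witten \cite{FMW}. The \emph{branch locus} $B(W)\subset N_0$ is the set over which the horizontal part has fewer distinct points than it has generically.

\subsection{Fourier--Mukai transform}

Let $N^o\subset N_0$ be the complement of a finite set, and let $D^o\subset J_{N^o}$ be a curve that is an unramified finite cover of $N^o$. Over small open subsets of $D^o$, the line bundles $L_q$ are defined on $M\times_ND^o$. The form $A_q$ is invariant under the affine changes of $y$, and a different lift of $q$ to $\C$ changes it by a gauge transformation. So on overlaps these local models are isomorphic, uniquely up to a constant in $U(1)$. Since $H^2(D^o,U(1))=0$, they glue to a line bundle with connection $\cP$, unique up to a flat line bundle on $D^o$. We fix one.

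Let $(E,\nabla)$ be a Hermitian bundle with unitary connection on $D^o$, whose rank may vary between components. Its \emph{Fourier--Mukai transform} $\mathcal{FM}(D^o,E,\nabla)$ is the push-forward of $E\otimes\cP$ under the covering $M\times_ND^o\to M_{N^o}$. Over a small disc it is $\bigoplus_q f^*(E_q,\nabla)\otimes L_q$, summed over the sheets of $D^o$. For a flat line bundle this is the construction of \cite[Section 2.6]{DJZ}, carried out in the charts of Proposition \ref{metric}.

\section{The main theorems}

Let $G$ be a compact Lie group and $P$ a principal $G$-bundle over $M$. Fix an embedding $G\subset SU(n)$, and let $\cV$ be the associated Hermitian bundle of rank $n$.

\begin{thm}\label{thm-main}
Let $f:M\to N$ be any elliptic K3 surface, $\alpha$ any K\"ahler class, and $\omega_t$ the Ricci-flat metric in $t\alpha+l$. Let $t_k\to0$, and let $\Xi_k$ be connections on $P$ that are anti-self-dual with respect to $\omega_{t_k}$. Write $V_k$ for $\cV$ with the holomorphic structure induced by $\Xi_k$. After passing to a subsequence, the following hold.
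\begin{itemize}
\item[i)] Each $V_k$ is semistable on the generic fiber. The spectral covers $D(V_k)$ converge as cycles to
\[
D_\infty=D_0+D',
\]
where $D_0$ is horizontal and $D'$ is vertical, and the branch loci $B(V_k)$ converge to a finite set $B_\infty$. The cardinality of
\[
S=S_N\cup B_\infty\cup\check f(D')
\]
is bounded in terms of $f$, $n$ and $c_2(\cV)$. Put $N^o=N\setminus S$.
\item[ii)] There are gauge transformations $u_k$ and a smooth connection $\Xi_0$ on $P|_{M_{N^o}}$ such that $u_k(\Xi_k)\to\Xi_0$ in $C^\infty_{\rm loc}(M_{N^o})$.
\item[iii)] For every compact $K\subset N^o$ there is a constant $C_K$ such that
\[
\sup_{M_K}|F_{\Xi_k}|_{\omega_{t_k}}\le C_Kt_k^{-1/2},\qquad \sup_{w\in K}\big\|F_{\Xi_k}|_{M_w}\big\|_{C^0}\le C_Kt_k .
\]
\item[iv)] For $w\in N^o$, the connection $\Xi_0$ on $\cV|_{M_w}$ is flat and isomorphic to $\bigoplus_{q\in D_0\cap J_w}L_q$, the points being counted with multiplicity.
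\end{itemize}
The convergence in ii) and the second norm in iii) refer to a fixed metric on $M$.
\end{thm}

Let $D^o$ be the reduced curve underlying $D_0\cap J_{N^o}$.

\begin{thm}\label{thm-limit}
The curve $D^o$ is an unramified cover of $N^o$. It carries a Hermitian bundle $E$, whose rank on each component is the multiplicity of that component in $D_0$, and a solution $(\nabla,\theta)$ of Hitchin's equations on $E$ with $\tr\theta=0$, such that
\[
(\cV,\Xi_0)\cong\mathcal{FM}(D^o,E,\nabla).
\]
The characteristic polynomial of $\theta$ extends meromorphically to the normalization of $(D_0)_{\rm red}$. On components of multiplicity one, $\theta=0$ and $\nabla$ is flat.
\end{thm}

The energy measures
\[
\mu_k=\frac1{8\pi^2}f_*\tr(F_{\Xi_k}\wedge F_{\Xi_k})
\]
on $N$ have mass $c_2(\cV)$, and we may assume that they converge weakly to a measure $\mu$. For $p\in N_0$, let $m_p$ be the multiplicity of $J_p$ in $D_\infty$.

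\begin{thm}\label{thm-energy}
On $N_0$ we have $\mu=\check f_*(\beta|_{D_0})+\sum_{p\in N_0}m_p\delta_p$. Consequently
\[
c_2(\cV)=\int_{D_0\cap J_{N_0}}\beta+\sum_{p\in N_0}m_p+\sum_{p\in S_N}\mu(\{p\}).
\]
\end{thm}

\subsection{Mirror symmetry}

Suppose that $M$ is as in \cite[Theorem 3.1]{DJZ}, so that $J\cong M$. The mirror described in \cite[Section 3.1]{DJZ} is a hyperK\"ahler rotation of $J$, under which holomorphic curves become special Lagrangian cycles. Theorems \ref{thm-main} and \ref{thm-limit} then show that every sequence of anti-self-dual connections on $P$ has a subsequence whose limit is the Fourier--Mukai transform of a special Lagrangian multisection of the mirror, equipped with a solution of Hitchin's equations. This is the form of Fukaya's conjecture considered in \cite{DJZ}, with no assumption on the bundles. The next remark shows that on multiple components, flat connections really must be replaced by solutions of Hitchin's equations.

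\subsection{Remarks}

\begin{rk}
Suppose that $\tau$ is not constant, and let $\Xi_k$ be the Levi-Civita connection of $\omega_{t_k}$, viewed as an $SU(2)$-connection. On a smooth fiber $TM$ is an extension of trivial line bundles, so $D_0=2\sigma$. As noted in \cite{DJZ}, the theorem there does not apply.

By Proposition \ref{metric}, the curvature in the coordinates $(x,Y)$ converges to that of $\omega^{SF}$. The section $Y=0$ is fixed by the isometry $Y\mapsto-Y$, so it is totally geodesic. Its metric $\im\tau\,|dw|^2$ has Gauss curvature $|\tau'|^2/2(\im\tau)^3$. Hence $F_{\Xi_0}(\partial_{x_1},\partial_{x_2})\ne0$ where $\tau'\neq0$, and $\nabla$ is not flat. The anti-self-duality equation then shows that the fiberwise curvature is exactly of order $t_k$, so the second estimate in Theorem \ref{thm-main} iii) is sharp.
\end{rk}

\begin{rk}
By Theorem \ref{thm-energy}, smooth convergence fails near every fiber with $m_p>0$. It also fails over a point where a smooth branch of $D_0$ is ramified, because $dA_q$ is unbounded there. On the other hand, no energy concentrates at a point of $N_0$ with $m_p=0$, however the sheets collide.
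\end{rk}

\begin{rk}
Theorem \ref{thm-energy} determines the total energy that concentrates on the singular fibers, but not how it is divided among them. We also do not determine which solutions of Hitchin's equations occur as limits, and we prove nothing about Fukaya's conjecture in higher dimensions.
\end{rk}

\section{The proof of Theorem \ref{thm-main}}

We write $\ep_k$ for the value of $\ep$ at $t_k$, and often drop the index $k$. The first step excludes bubbles at the scale of the fibers, as in \cite{DS} and \cite[Proposition 4.1]{DJZ}.

\begin{prop}\label{bubbles}
There is $\delta_1>0$ with the following property. Let $S_1=\{p\in N:\mu(\{p\})\ge\delta_1\}$. Each point outside the finite set $S_N\cup S_1$ has a neighborhood over which, uniformly,
\[
\ep_k^2|F_{\Xi_k}|\to0,\qquad \nabla^\ell\Lambda F_{\Xi_k}=O(\ep_k^\infty)\quad\text{for all }\ell .
\]
\end{prop}

\begin{proof}
Take $\delta_1<1$ below the threshold in the small energy estimate for instantons on nearly Euclidean balls \cite[Section 4.4]{DK}. Choose a disc $U$ about the point with $\mu(\overline U)<\delta_1$. That estimate, applied on balls of radius comparable to $\ep$, and Lemma \ref{regularity} give $|\nabla^\ell F|\le C_\ell\ep^{-2-\ell}$ over a smaller disc. Since $F\wedge\omega_t=0$, Proposition \ref{metric} gives the second assertion.

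If the first assertion fails, rescale by $\ep^{-1}$ about points where $\ep^2|F|\ge c$. A subsequence converges smoothly to a non-flat instanton on $\C\times T^2$, for a flat product metric, with $\frac1{8\pi^2}\int\tr(F\wedge F)\le\delta_1<1$. But for an instanton of finite energy on $\C\times T^2$ this number is an integer \cite{We1,Mo1}. This is a contradiction.
\end{proof}

By Lemma \ref{normal}, $V_k$ and $\End V_k$ are semistable on some smooth fiber for large $k$. Their spectral covers are therefore defined. The following local notion is set up so that it passes to the summands in our induction.

\begin{defn}\label{admissible}
Let $\ep_k\to0$, and let $R_k\to\infty$ with $R_k\le C/\ep_k$. A sequence of unitary connections of rank $n$ over $U\times T_{\ep_k}$, with $F^{0,2}=0$, is \emph{admissible at scale $R_k$} if the following hold uniformly on $U$.
\begin{itemize}
\item[(a)] $\ep_k^2|F|\to0$.
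\item[(b)] $\nabla^\ell\Lambda F=O(R_k^{-\infty})$ for every $\ell$.
\item[(c)] The spectrum of $\cD$ is represented, with multiplicities, by functions $\lambda_{j,k}=2\pi\ii q_{j,k}/\ep_k$, $1\le j\le n$, where the $q_{j,k}$ are holomorphic and converge uniformly. Moreover there are numbers $0\le\rho_{ij,k}\le CR_k$ with
\[
c\,\rho_{ij,k}\le\dist(\lambda_{i,k}-\lambda_{j,k},\Gamma_{\ep_k})\le|\lambda_{i,k}-\lambda_{j,k}|\le C\rho_{ij,k}.
\]
\end{itemize}
\end{defn}

The last condition is a Harnack inequality. In our situation it is supplied by the next result, which is proved in Section 5.

\begin{prop}\label{harnack}
The degree of $D(V_k)$ and the cardinality of $B(V_k)$ are bounded in terms of $f$, $n$ and $c_2(\cV)$. Pass to a subsequence along which both converge, and define $S$ as in Theorem \ref{thm-main}. Then each point outside $S\cup S_1$ has a neighborhood on which a further subsequence satisfies {\rm (c)} with $R_k=1/\ep_k$.
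\end{prop}

Given an admissible sequence, pass to a subsequence so that each $\rho_{ij,k}$ either stays bounded or tends to infinity. Boundedness of $\rho_{ij,k}$ is an equivalence relation on the indices, and we call its classes \emph{clusters}. For a cluster $I$, let $q_{I,k}$ and $\lambda_{I,k}$ be the averages of $q_{j,k}$ and $\lambda_{j,k}$ over $j\in I$.

By Section \ref{fibers}, the bundle splits holomorphically according to the clusters. Let $\vartheta_k$ be the holomorphic endomorphism that equals $\varphi-\lambda_{I,k}$ on the summand of $I$. It is unchanged if we twist by some $L_q$, or shift the representatives of a cluster by a common lattice element. The main analytic result is the following. It is proved in Section 7.

\begin{prop}\label{local}
Let $\Xi_k$ be admissible. After passing to a subsequence and shrinking $U$, there are unitary frames in which
\begin{equation}\label{decomp}
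\Xi_k=\bigoplus_I\big(A_{q_{I,k}}\mathrm{Id}+\Xi_{I,k}\big)+b_k ,
\end{equation}
with the following properties.
\begin{itemize}
\item[i)] In the coordinates $(x,Y)$, each $\Xi_{I,k}$ converges in $C^\infty$ to a connection $B_I+\Psi_{I,1}dY_1+\Psi_{I,2}dY_2$ that is independent of $Y$. The pair $(B_I,\frac12\Phi_Idw)$, where $\Phi_I=\tau\Psi_{I,1}-\Psi_{I,2}$, solves \eqref{hitchin}. The eigenvalues of $\Phi_I$ are the limits of $\lambda_{j,k}-\lambda_{I,k}$ for $j\in I$.
\item[ii)] $\nabla^\ell b_k\to0$ uniformly, for every $\ell\ge0$.
\item[iii)] $\vartheta_k\to\bigoplus_I\Phi_I$ uniformly.
\end{itemize}
\end{prop}

Because of ii), it does not matter whether $\nabla$ in ii) refers to $\Xi_k$ or to its block diagonal part.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Part i) follows from Proposition \ref{harnack} and the compactness of the space of cycles of bounded degree in $J$.

We prove the other parts over $N\setminus(S\cup S_1)$. Sections 8 and 9 use convergence only over this set, and we show in Section 9 that $S_1\subset S$. That will complete the proof.

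Near any point outside $S\cup S_1$, a subsequence of $\Xi_k$ is admissible at scale $1/\ep_k$, by Propositions \ref{bubbles} and \ref{harnack}. Apply Proposition \ref{local}, and return to the fixed coordinates $(x,y)$. Since $dY=\ep\,dy$ and $\partial_y=\ep\,\partial_Y$, the block diagonal part of \eqref{decomp} converges smoothly to
\begin{equation}\label{limit}
\bigoplus_I\big(A_{q_I}\mathrm{Id}+B_I\big),\qquad q_I=\lim_k q_{I,k}.
\end{equation}
For the same reason, all covariant derivatives of $b_k$ in these coordinates tend to zero. Hence $b_k\to0$ in $C^\infty$, and $\Xi_k$ converges smoothly to \eqref{limit}.

In the coordinates $(x,Y)$, the curvature is $\bigoplus_IdA_{q_{I,k}}\mathrm{Id}+O(1)$. The first term is $O(\ep^{-1})$ and vanishes on the fibers. As $F_{y_1y_2}=\ep^2F_{Y_1Y_2}$, this gives iii) locally, and \eqref{limit} gives iv).

Now use a countable cover and a diagonal subsequence. All covariant derivatives of $F_{\Xi_k}$ are then locally bounded over $N\setminus(S\cup S_1)$ with respect to a fixed metric. These bounds are gauge invariant, so they hold for the $G$-connections. Thus the $G$-connection forms in radial gauges are locally bounded in every $C^\ell$. The usual patching argument \cite[Section 4.4]{DK}, \cite{We2} gives the global gauge transformations in ii).
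\end{proof}

\section{A Harnack inequality for spectral covers}

\begin{lem}\label{degree}
Let $W$ be a holomorphic bundle of rank $r$ on $M$ with $c_1(W)=0$ that is semistable on some smooth fiber. Then $D(W)$ is an algebraic curve, and its degree is bounded in terms of $f$, $r$ and $c_2(W)$.
\end{lem}

\begin{proof}
We first extend the horizontal part across a singular fiber, following \cite{FMW}. Let $s$ be a section of $f$ over a disc $\Delta$ about a point of $S_N$. The sheaf $f_*W(s)$ is free of rank $r$. On a smooth fiber where $W$ is semistable, the determinant of $f^*f_*W(s)\to W(s)$ vanishes exactly at the spectral points, under the isomorphism $M_\Delta\cong J_\Delta$ defined by $s$. This covers all but countably many fibers. So the horizontal part of $D(W)$ is analytic in $J$, and hence algebraic.

For the bound, it suffices to show that the degrees are bounded along any sequence $W_k$ with fixed $r$ and $c_2$. Choose a smooth curve $Z$ in our very ample system that is not a component of any $D(W_k)$, and that avoids the points where their horizontal parts meet the singular fibers. These are countably many conditions, each satisfied by a general member. Let $M_Z$ be a resolution of $M\times_NZ$, with maps $f_Z:M_Z\to Z$ and $g:M_Z\to M$.

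There is a line bundle $\cL$ on $M_Z$ whose restriction to the fiber over each $q\in Z\cap J_{N_0}$ is $L_q^{-1}$. Indeed, a local section of $f$ identifies $M$ with $J$. This gives two local sections of $f_Z$, the constant one and the tautological one, and their difference defines such a bundle locally over $Z$. These local bundles define a section of $R^1f_{Z*}\cO^*$. Since $H^2(Z,\cO^*)=0$, the Leray sequence lifts this section to a line bundle on $M_Z$.

The sheaf $f_{Z*}(g^*W_k\otimes\cL)$ is torsion-free of rank zero, so it vanishes. The sheaf $R^1f_{Z*}(g^*W_k\otimes\cL)$ is torsion. At a point of $Z$ over $N_0$, its length is the order of vanishing of the determinant that defines $D(W_k)$. By Riemann--Roch,
\[
(D(W_k)\cdot Z)_{\text{over }N_0}\le-\chi(g^*W_k\otimes\cL)=\deg(g)\,c_2(W_k)-r\chi(\cL).
\]
Every vertical component meets $Z$, so there are finitely many of them, and $D(W_k)$ is algebraic. By the choice of $Z$, the left side is its degree.
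\end{proof}

\begin{proof}[Proof of Proposition \ref{harnack}]
Apply Lemma \ref{degree} to $V_k$ and $\End V_k$. The horizontal part of $D(\End V_k)$ consists of the differences of the points of the horizontal part of $D(V_k)$. So every point of $B(V_k)$ is the image of a point where $\sigma$ meets another horizontal component of $D(\End V_k)$. The number of such points is bounded in terms of the degree. This proves the first assertion.

Let $U$ be a small disc whose closure avoids $S\cup S_1$. For large $k$, the curve $D(V_k)$ over $U$ is the sum of the graphs of holomorphic functions $q_{1,k},\dots,q_{n,k}$. Any two graphs are equal or disjoint, and we use the same lift for equal graphs. Since $D_\infty$ has no vertical component over $\overline U$, after shrinking $U$ we can choose bounded lifts. Passing to a subsequence and shrinking again, $q_{j,k}\to q_j$ uniformly, and the pattern of equalities does not depend on $k$. By Hurwitz's theorem, $q_i$ and $q_j$ are congruent modulo $\Z+\tau\Z$ either everywhere or nowhere. In the first case we adjust the lifts so that $q_i=q_j$.

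If $q_i$ and $q_j$ are nowhere congruent, (c) holds with $\rho_{ij,k}=1/\ep_k$. If $q_{i,k}=q_{j,k}$, it holds with $\rho_{ij,k}=0$. In the remaining case $g_k=q_{i,k}-q_{j,k}$ has no zeros and tends to zero. Its graph lies on a component of $D(\End V_k)$, which has bounded degree. Taking the image under the fixed rational map $(\zeta,\sx)$, we obtain
\begin{equation}\label{algebraic}
Q_k\big(\zeta,\sx(g_k)\big)=0
\end{equation}
for an irreducible polynomial $Q_k$ of degree at most some fixed $\nu$.

By \eqref{weier}, $h_k=1/\sx(g_k)$ is holomorphic and has no zeros, and $|h_k|$ is uniformly comparable to $|g_k|^2$. By \eqref{algebraic}, $h_k$ is either constant or takes each value at most $\nu$ times. Let $w_0$ be the center of $U$, and let $H_k$ be the holomorphic $(\nu+1)$-th root of $h_k/h_k(w_0)$ with $H_k(w_0)=1$. Then $H_k$ omits $0$, $\infty$, and at least one $(\nu+1)$-th root of unity. By Montel's theorem the $H_k$ form a normal family. Every limit equals $1$ at $w_0$, so by Hurwitz's theorem it is finite and has no zeros. Thus $|g_k|$ is uniformly comparable to $|g_k(w_0)|$ on a smaller disc, and (c) holds with $\rho_{ij,k}=|g_k(w_0)|/\ep_k$.
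\end{proof}

\section{$C^0$ bounds on curvature}

We first show that when the curvature and the spectrum are bounded, the connections converge to a solution of Hitchin's equations. In the next lemma the period $\tau$ may depend on $k$, provided that it converges smoothly.

\begin{lem}\label{frame}
Let $\ep_k\to0$, and let $\Xi_k$ be unitary connections over $U\times T_{\ep_k}$ with $F^{0,2}=0$. Suppose that $F$ is bounded, that $\nabla^\ell\Lambda F\to0$ for all $\ell$, and that the spectrum of $\cD$ stays within a bounded distance of $\Gamma_{\ep_k}$. Then over any smaller disc $U'$ there are unitary frames in which a subsequence converges, in $C^\infty(U'\times\R^2)$, to a connection that is independent of $Y$ and anti-self-dual for $\omega^{SF}$.

Write $\cD=X+\Phi$ for the limit. On each fiber, the bounded representatives of the spectrum converge to the eigenvalues of $\Phi$, and the associated endomorphisms $\varphi$ converge to $\Phi$. Both limits are uniform.
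\end{lem}

\begin{proof}
By Lemma \ref{regularity}, all covariant derivatives of $F$ are bounded. So the radial gauge frame $s$ of the pulled-back bundle over $U'\times\{|Y|<1\}$ has bounded covariant derivatives of all orders. By Lemma \ref{normal} iii), the holonomy around each coordinate circle is $1+O(\ep)$.

Let $Y$ and $Y+\ep m$, with $m\in\Z^2$, lie in a ball of small radius $r$ about the origin. Join them by a path of length at most $4r$ that is parallel to the axes. Its image in $T_\ep$ is a product of at most $4r/\ep$ coordinate circles, so its holonomy is $1+O(r)$. Since $\nabla s$ is bounded, the frames $s(x,Y)$ and $s(x,Y+\ep m)$ of the same vector space differ by at most $Cr$.

Fix $r$ small, independently of $k$, and choose a bump function $\chi\ge0$ of integral one supported in $\{|Y|<r\}$. Put
\[
\tilde s(x,Y)=\ep^2\sum_{m\in\Z^2}\chi(Y+\ep m)\,s(x,Y+\ep m).
\]
This is defined on $U'\times T_\ep$. The sum has $O(\ep^{-2})$ terms, so all covariant derivatives of $\tilde s$ are bounded. The weights add up to $1+o(1)$, so $\tilde s$ is within $Cr+o(1)$ of a unitary frame. In the unitary frame $\tilde s(\tilde s^*\tilde s)^{-1/2}$, the connection form is therefore bounded in every $C^\ell$.

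A subsequence converges smoothly. The limit is independent of $Y$ because the periods tend to zero, and it satisfies $F^{0,2}=0$ and $\Lambda F=0$. On the fiber over $w$ we have $\cD=X+\Phi(w)+o(1)$, so the last assertions follow from Lemma \ref{normal} i).
\end{proof}

The next proposition is the analogue of the first half of Simpson's main estimate.

\begin{prop}\label{curvature}
Let $\Xi_k$ have $F^{0,2}=0$ and satisfy {\rm (a)} and {\rm (b)} of Definition \ref{admissible}. Suppose that the spectrum of $\cD$ lies within $C\rho_k$ of $\Gamma_{\ep_k}$, where $\rho_k\ge1$. Then $|F|\le C'\rho_k^2$ over any smaller disc.
\end{prop}

\begin{proof}
Suppose that this fails along a subsequence over $U'$, and choose a disc $U''$ with $U'\subset\subset U''\subset\subset U$. Let $(w_k,Y_k)$ maximize $\dist(w,\partial U'')^2|F|$ over $\overline{U''}\times T_{\ep_k}$. Put
\[
s_k=\dist(w_k,\partial U''),\qquad r_k=|F|(w_k,Y_k)^{-1/2}.
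\]
Then $s_k/(r_k\rho_k)\to\infty$, so $s_k/r_k\to\infty$ and $r_k\rho_k\to0$. By (a), $\ep_k/r_k\to0$. Also $|F|\le4r_k^{-2}$ where $|w-w_k|\le s_k/2$.

Center the coordinates at $(w_k,Y_k)$ and rescale them by $r_k^{-1}$. We obtain connections over $\{|w|<s_k/2r_k\}\times T_{\ep_k/r_k}$, with period tending to a constant along a subsequence. They satisfy $|F|\le4$, $|F|(0)=1$, and $\nabla^\ell\Lambda F\to0$. The operator $\cD$ has been multiplied by $r_k$, so the distance from its spectrum to the lattice tends to zero.

Fix a large number $L$. Lemma \ref{frame} gives a limiting solution of Hitchin's equations on $\{|w|\le L\}$, with $\tau$ constant and $\Phi$ nilpotent. The following constants do not depend on $L$. By \eqref{henrici},
\[
|\Phi|^2\le C|[\Phi,\Phi^*]|\le C|F|\le4C .
\]
Since $\tau$ is constant, each component of $F$ is linear in $\nabla_w\Phi$, its adjoint, and $[\Phi,\Phi^*]$. So \eqref{bochner} gives $\Delta|\Phi|^2\ge c|F|^2$. By Lemma \ref{regularity}, $|F|\ge\frac12$ on a disc of fixed radius about $0$. Hence the mean of $|\Phi|^2$ over the circle $|w|=L$ is at least $c\log L$. For $L$ large this is a contradiction.
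\end{proof}

\section{Splitting at the largest scale}

We now show that a gap in the spectrum that is comparable to its diameter splits the connection up to negligible errors.

\begin{prop}\label{splitting}
Let $(V_k,\Xi_k)$ be admissible, and suppose that $\rho_k=\max_{i,j}\rho_{ij,k}\to\infty$. Suppose that the indices are divided into two non-empty sets, with $\rho_{ij,k}\ge c\rho_k$ whenever $i$ and $j$ lie in different sets. Let $V_k=V_k'\oplus V_k''$ be the corresponding holomorphic splitting. Let $\Pi$ be the projection onto $V_k'$ along $V_k''$, and $\Pi_0$ the orthogonal projection onto $V_k'$. Then over any smaller disc,
\[
\Pi-\Pi_0=O(\rho_k^{-\infty}),\qquad \nabla^\ell\Pi_0=O(\rho_k^{-\infty})\quad\text{for }\ell\ge1 .
\]
\end{prop}

\begin{proof}
We shrink $U$ several times. Twist by $L_{q_{1,k}}^{-1}$. This preserves (b), and it preserves (a) because $|dA_{q_{1,k}}|\le C/\ep$. It does not change the connection on $\End V_k$. The spectrum now lies within $C\rho$ of the lattice, so $|F|\le C\rho^2$ by Proposition \ref{curvature}.

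\emph{Step 1: an estimate on each fiber.} Take the frame $e$ of Lemma \ref{normal} ii). It is unitary up to $o(1)$, and $\cD=X+\varphi$ with $|[\varphi,\varphi^*]|\le C\rho^2$. By \eqref{henrici}, the strictly upper triangular part of any Schur form of $\varphi$ is $O(\rho)$.

A triangular matrix of fixed size, whose diagonal entries have modulus at least $c\rho$ and whose other entries are $O(\rho)$, has inverse $O(\rho^{-1})$. We use this twice. First, in the frame $e$, the projection $\Pi$ is a spectral projection of $\varphi$. It is the integral of the resolvent over a contour of length $O(\rho)$ that stays at distance at least $c\rho$ from the eigenvalues. Hence
\begin{equation}\label{Pibound}
|\Pi|\le C .
\end{equation}

Second, let $\xi$ be an endomorphism of $V_k|_{M_w}$ with $\xi=(1-\Pi)\xi\Pi$. In the frame $e$ it is a function with values in $\Hom(E',E'')$, where $E',E''\subset\C^n$ are the image and kernel of $\Pi$. By \eqref{Pibound}, the two natural norms on such functions are uniformly equivalent. On the Fourier mode with eigenvalue $\lambda\in\Gamma_\ep$, the operator $[\cD,\cdot\,]$ is
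\[
\xi\mapsto\lambda\xi+\varphi|_{E''}\,\xi-\xi\,\varphi|_{E'} .
\]
In Schur bases of $E'$ and $E''$ this is triangular. Its diagonal entries have modulus at least $c\rho$ by (c). Its other entries are $O(\rho)$, since each of the two bases extends to a Schur basis of $\C^n$. Therefore
\begin{equation}\label{spectralgap}
\|\xi\|_{L^2(M_w)}\le C\rho^{-1}\|[\cD,\xi]\|_{L^2(M_w)} .
\end{equation}

In the orthogonal splitting $V_k'\oplus(V_k')^\perp$, write $\Pi=\left(\begin{smallmatrix}1&\gamma\\0&0\end{smallmatrix}\right)$. The lower left block of $\xi=(1-\Pi)\Pi^*\Pi$ is $\gamma^*$, so $|\gamma|\le|\xi|$. Since $[\cD,\Pi]=0$, we have $[\cD,\xi]=(1-\Pi)[\cD,\Pi^*]\Pi$. Now \eqref{Pibound} and \eqref{spectralgap} give
\begin{equation}\label{poincare}
\|\gamma\|_{L^2(M_w)}\le C\rho^{-1}\|\nabla\Pi\|_{L^2(M_w)} .
\end{equation}

\emph{Step 2: decay over the base.} Let $v(w)$ be the mean of $|\gamma|^2=|\Pi|^2-\operatorname{rank}\Pi$ over $M_w$. It is bounded by \eqref{Pibound}. Because $\Pi$ is holomorphic, the Bochner formula gives
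\[
\Lambda\,\ii\partial\bar\partial|\Pi|^2\ge c|\nabla\Pi|^2-C|\Lambda F|\,|\Pi|^2 .
\]
Translations in $Y$ are holomorphic isometries, so we may average this over the fibers. On functions of $w$, the operator $\Lambda\,\ii\partial\bar\partial$ is $(2\im\tau)^{-1}\Delta$. Using \eqref{poincare}, (b), and $\rho\le CR_k$, we obtain
\[
\Delta v\ge\kappa^2\rho^2v-O(\rho^{-\infty})
\]
for a constant $\kappa>0$. On a square of fixed half-side $a$, centered at any point taken as the origin, compare $v$ with
\[
C\,\frac{\cosh(\kappa\rho x_1)+\cosh(\kappa\rho x_2)}{\cosh(\kappa\rho a)}+O(\rho^{-\infty}).
\]
The maximum principle gives $v=O(\rho^{-\infty})$ on a smaller disc.

\emph{Step 3: derivatives.} Apply Lemma \ref{regularity} on balls of radius $\rho^{-1}$. Elliptic estimates for the bounded holomorphic section $\Pi$ then give $|\nabla^\ell\Pi|\le C_\ell\rho^\ell$. Since $\rho^{-1}\ge c\ep$, the mean of $|\Pi-\Pi^*|^2=2|\gamma|^2$ over such a ball in $U\times\R^2$ is at most $C\sup v=O(\rho^{-\infty})$. By interpolation, $\nabla^\ell(\Pi-\Pi^*)=O(\rho^{-\infty})$ for all $\ell\ge0$.

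Finally, $\nabla^{0,1}\Pi=0$ and $\nabla^{1,0}\Pi=\nabla^{1,0}(\Pi-\Pi^*)$. So $\nabla^\ell\Pi=O(\rho^{-\infty})$ for $\ell\ge1$. The identity $\Pi_0=\Pi(1+\Pi-\Pi^*)^{-1}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
We use induction on the number of clusters.

If there is one cluster $I$, twist by $L_{q_{I,k}}^{-1}$, so that the spectrum has bounded representatives. Proposition \ref{curvature}, with $\rho_k=1$, bounds the curvature. Lemma \ref{frame} then gives all the assertions, with $b_k=0$.

If there are several clusters, then $\rho_k=\max\rho_{ij,k}\to\infty$. Pass to a subsequence along which every ratio $\rho_{ij,k}/\rho_k$ converges. The condition $\rho_{ij,k}/\rho_k\to0$ is an equivalence relation with at least two classes, each a union of clusters. Apply Proposition \ref{splitting} to one class and its complement.

Let $\Xi_k'$ and $\Xi_k''$ be the induced connections on $V_k'$ and $(V_k')^\perp$. Then
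\[
\Xi_k=(\Xi_k'\oplus\Xi_k'')+b,\qquad b=(1-2\Pi_0)\nabla\Pi_0 ,
\]
and $b$ is $O(\rho_k^{-\infty})$ together with all its covariant derivatives. The connections $\Xi_k'$ and $\Xi_k''$ are the Chern connections of the holomorphic bundles $V_k'$ and $V_k/V_k'\cong V_k''$, so their spectra are the two parts of the original spectrum. The curvature of $\Xi_k'\oplus\Xi_k''$ differs from that of $\Xi_k$ by $O(\rho_k^{-\infty})$, with all covariant derivatives. Since $\rho_k\le CR_k$, both sequences satisfy (a), and they satisfy (b) at scale $\rho_k$. They satisfy (c) at this scale because $\rho_{ij,k}\le\rho_k$.

Thus both are admissible at scale $\rho_k$, and each has fewer clusters. The induction hypothesis gives \eqref{decomp}, i) and ii). For iii), let $\vartheta_k'$ and $\vartheta_k''$ be the endomorphisms attached to $\Xi_k'$ and $\Xi_k''$. They are bounded by induction, and
\[
\vartheta_k=\vartheta_k'\Pi+(1-\Pi)\vartheta_k''(1-\Pi_0).
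\]
Since $\Pi-\Pi_0\to0$, we get $\vartheta_k-\vartheta_k'\oplus\vartheta_k''\to0$.
\end{proof}

\section{The proof of Theorem \ref{thm-limit}}

We work over $N\setminus(S\cup S_1)$, which Section 9 shows to be $N^o$. In the proof of Proposition \ref{harnack} we saw that two limiting sheets $q_i$ and $q_j$ are either equal or disjoint. So $D^o$ is an unramified cover.

Over a disc $U$, the frames of Proposition \ref{local} and the global gauge of Theorem \ref{thm-main} differ by unitary maps. These maps intertwine two smoothly convergent sequences of connection forms, so a subsequence of them converges smoothly. Thus $\Xi_0$ is locally isomorphic to \eqref{limit}. After taking a diagonal subsequence, the endomorphisms $\vartheta_k$ also converge uniformly in the global gauge over each disc.

For $q\in D^o$ over $w$, let $E_q$ be the space of parallel sections of $\cV\otimes\cP^{-1}$ on $M_w\times\{q\}$. This space has a natural metric, and differentiation in the base directions gives a unitary connection $\nabla$ on $E$. By \eqref{limit}, $(E,\nabla)$ is locally the direct sum of the $B_I$ over the clusters with $q_I=q$. So $E$ has the stated rank, and evaluation gives an isomorphism $\mathcal{FM}(D^o,E,\nabla)\cong(\cV,\Xi_0)$.

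Where two discs overlap, they divide the sheets of $D(V_k)$ into the same clusters for large $k$. Indeed, on both discs the distances between the $\lambda_{j,k}$ modulo $\Gamma_{\ep_k}$ are bounded within a cluster and tend to infinity between clusters. Since $X\otimes dw$ does not depend on the chart, the forms $\vartheta_k\,dw$ agree on overlaps. Their limits therefore define a global Higgs field $\theta$ on $E$, given locally by $\bigoplus_I\frac12\Phi_Idw$. By Proposition \ref{local} i), $(\nabla,\theta)$ solves Hitchin's equations and $\tr\theta=0$. In rank one this forces $\theta=0$ and $F_\nabla=0$.

It remains to study the characteristic polynomial. Let $i$ and $j$ lie in the same cluster, and suppose that $\lambda=\lim(\lambda_{i,k}-\lambda_{j,k})$ is not identically zero. With $g_k=q_{i,k}-q_{j,k}$, formula \eqref{weier} gives
\[
\ep_k^2\,\sx(g_k)\longrightarrow-4\pi^2\Big(\lambda\frac{dw}{d\zeta}\Big)^{-2}.
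\]
By \eqref{algebraic}, the left side satisfies a polynomial equation in $\zeta$ of bounded degree. Normalizing the coefficients and passing to a limit shows that $\lambda\,dw/d\zeta$ is an algebraic function of $\zeta$. The eigenvalues of $\Phi_I$ are averages of such differences. So the coefficients of the characteristic polynomial of $\theta/d\zeta$ are holomorphic functions on $D^o$ that are algebraic over $\C(\zeta)$. They extend meromorphically over the punctures. \qed

\section{The proof of Theorem \ref{thm-energy}}

Over $N\setminus(S\cup S_1)$ the convergence is smooth. By \eqref{limit} and \eqref{abelian}, the limiting density there is $\check f_*(\beta|_{D_0})$, since the curvatures $F_{B_I}$ contribute nothing for degree reasons. It remains to prove that $\mu(\{p\})=m_p$ for each $p\in N_0$. We do this by comparing $\Xi_k$ with a connection that is flat on the fibers.

Choose a small disc $\Delta$ about $p$, whose closure contains no other point of $S\cup S_1$. In the coordinates $\check y$, we have $J_{\overline\Delta}=\overline\Delta\times\R^2/\Z^2$. If $\Delta$ is small, $D_0$ lies over $\overline\Delta$ in a union of sets $\overline\Delta\times K_\nu$, where the $K_\nu$ are small disjoint round discs with centers $o_\nu$. Lift each $K_\nu$ to $\R^2$, so that $\check y$ becomes single-valued on $D_0\cap J_{\overline\Delta}$. Choose a point $s\in\R^2/\Z^2$ outside all the $K_\nu$. It defines a holomorphic section $s$ of $J_\Delta$ that is disjoint from $D_0$, and a flat line bundle $L_s$ on $M_\Delta$. Since $D(V_k)\to D_\infty$,
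\begin{equation}\label{count}
(D(V_k)\cdot s)_{\text{over }\Delta}=m_p\qquad\text{for large }k .
\end{equation}

Over $\Delta\setminus\{p\}$, Theorem \ref{thm-limit} shows that $\Xi_0$ is the push-forward of $\nabla+A_q$ from $D^o$, after absorbing a flat line bundle into $E$. Let $\chi:\overline\Delta\to[0,1]$ equal $1$ near $\partial\Delta$ and $0$ near $p$. On the part of $D_0$ in $\overline\Delta\times K_\nu$, replace $\check y$ in the formula for $A_q$ by
\[
\tilde y=o_\nu+\chi\,(\check y-o_\nu)\in K_\nu .
\]
On a small annulus about $p$, the new connection has the form $\bigoplus_\nu f^*E_\nu\otimes L_{o_\nu}$. Extend the bundles $E_\nu$ and their connections over the inner disc in any way.

We obtain a connection $\Xi^\flat$ over $M_\Delta$ that equals $\Xi_0$ near the boundary and is flat on each fiber. The fiberwise Cauchy--Riemann operators of $\Xi^\flat\otimes L_s^{-1}$ are invertible, because $s\notin K_\nu$. By \eqref{abelian} and Stokes' theorem,
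\begin{equation}\label{cap}
\frac1{8\pi^2}\int_{M_\Delta}\tr(F_{\Xi^\flat}\wedge F_{\Xi^\flat})=\int_{D_0\cap J_\Delta}d\tilde y_1\wedge d\tilde y_2=\int_{D_0\cap J_\Delta}\beta .
\end{equation}
Since $u_k(\Xi_k)\to\Xi_0$ smoothly near the boundary, there are connections $\Xi_k^\flat\to\Xi^\flat$ that agree with $u_k(\Xi_k)$ there. For large $k$, their fiberwise operators twisted by $L_s^{-1}$ are still invertible.

Glue $\Xi_k$ to $\Xi_k^\flat$ over the double of $\Delta$, and twist by $L_s^{-1}$. This gives a family of Cauchy--Riemann operators of index zero on $T^2$, parametrized by a sphere. The canonical section of its determinant line bundle has no zeros on the half carrying $\Xi^\flat_k$. On the other half, its zeros are counted by \eqref{count}. The vertical tangent bundle is trivial and $L_s$ is flat. So by the families index theorem \cite{AS}, the number of zeros is the integral of $-\mathrm{ch}_2$ of the glued bundle. That is,
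\[
m_p=\mu_k(\Delta)-\frac1{8\pi^2}\int_{M_\Delta}\tr(F_{\Xi_k^\flat}\wedge F_{\Xi_k^\flat}).
\]
Letting $k\to\infty$ and using \eqref{cap}, we get $\mu(\Delta)=m_p+\int_{D_0\cap J_\Delta}\beta$. Shrinking $\Delta$ gives $\mu(\{p\})=m_p$. This proves Theorem \ref{thm-energy}.

In particular, every point of $S_1\cap N_0$ has $m_p>0$, so $S_1\subset S$. This also completes the proofs of Theorems \ref{thm-main} and \ref{thm-limit}. \qed

\appendix
\section{Semi-flat approximation of the Ricci-flat metrics}

We prove Proposition \ref{metric}. Fix K\"ahler forms $\omega_M\in\alpha$ and $\omega_N\in c_1(\cO_N(1))$, and write
\[
\omega_t=t\omega_M+f^*\omega_N+\ii\partial\bar\partial\phi_t .
\]
We use the following known estimate \cite{To,GTZ,HT}: over compact subsets of $N_0$, the metric $\omega_t$ is uniformly equivalent to $t\omega_M+f^*\omega_N$.

Start with any local section, and let a bar denote the average over the holomorphic $T^2$-action by translations in $y$. The form $\bar\omega_M$ is closed and invariant, with area one on the fibers. So there are real functions $s_1,s_2$ on $U$ such that
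\[
\bar\omega_M=d(y_1+s_1)\wedge d(y_2+s_2)+(\text{a form on }U).
\]
The condition $\bar\omega_M\wedge\Omega=0$ reads $(ds_1+\tau ds_2)\wedge dw=0$, which says that $s_1+\tau s_2$ is holomorphic. After changing the section, we may thus assume that $s_1=s_2=0$. Since $\bar\phi_t$ is a function on $U$,
\[
\bar\omega_t=t\,dy_1\wedge dy_2+\varrho_t(w)\,dx_1\wedge dx_2
\]
for some function $\varrho_t$.

On bounded sets in the holomorphic coordinates $(w,\ep z)$, the K\"ahler metric $\omega_t$ is uniformly equivalent to the Euclidean metric and has constant determinant. The interior estimates for the complex Monge--Amp\`ere equation bound its coefficients in every $C^\ell$, as in \cite[Proposition 4.3]{GTZ} and \cite{HT}. The same bounds hold in the coordinates $(x,Y)$.

We now argue as in \cite[Appendix A]{DJZ}. A function $h$ on $T_\ep$ of mean zero satisfies $\sup|h|\le C\ep\sup|\partial_Yh|$. Applying this repeatedly to the coefficients of $\omega_t-\bar\omega_t$ and their derivatives gives $\omega_t-\bar\omega_t=O(\ep^\infty)$ in every $C^\ell$. Finally,
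\[
\omega_t^2=\tfrac12tc_t\,\Omega\wedge\overline\Omega=2tc_t\im\tau\,dx_1\wedge dx_2\wedge dy_1\wedge dy_2 ,
\]
so $\varrho_t=c_t\im\tau+O(\ep^\infty)$. Dividing by $c_t$ proves the proposition. \qed

\begin{thebibliography}{99}

\bibitem{AS} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic operators. IV}, Ann. of Math. 93 (1971), 119--138.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{BSV} M. Bershadsky, V. Sadov and C. Vafa, \emph{D-branes and topological field theories}, Nuclear Phys. B 463 (1996), 420--434.

\bibitem{DJ} V. Datar and A. Jacob, \emph{Hermitian--Yang--Mills connections on collapsing elliptically fibered K3 surfaces}, J. Geom. Anal. 32 (2022), Paper No. 69.

\bibitem{DJZ} V. Datar, A. Jacob and Y. Zhang, \emph{Adiabatic limits of anti-self-dual connections on collapsed K3 surfaces}, J. Differential Geom. 118 (2021), 223--296. Numbering refers to arXiv:1809.08583.

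\bibitem{DEL} R. Donagi, L. Ein and R. Lazarsfeld, \emph{Nilpotent cones and sheaves on K3 surfaces}, Contemp. Math. 207 (1997), 51--61.

\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{DS} S. Dostoglou and D. Salamon, \emph{Self-dual instantons and holomorphic curves}, Ann. of Math. 139 (1994), 581--640.

\bibitem{FMW} R. Friedman, J. Morgan and E. Witten, \emph{Vector bundles over elliptic fibrations}, J. Algebraic Geom. 8 (1999), 279--401.

\bibitem{Fu} J. Fu, \emph{Limiting behavior of a class of Hermitian Yang--Mills metrics, I}, Sci. China Math. 62 (2019), 2155--2194.

\bibitem{FZ} J. Fu and D. Zhang, \emph{Limiting behavior of a class of Hermitian Yang--Mills metrics, II: Exponential approximation}, arXiv:2608.29554.

\bibitem{Fuk} K. Fukaya, \emph{Multivalued Morse theory, asymptotic analysis and mirror symmetry}, Proc. Sympos. Pure Math. 73 (2005), 205--278.

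\bibitem{GTZ} M. Gross, V. Tosatti and Y. Zhang, \emph{Collapsing of abelian fibered Calabi--Yau manifolds}, Duke Math. J. 162 (2013), 517--551.

\bibitem{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000), 475--546.

\bibitem{HT} H.-J. Hein and V. Tosatti, \emph{Remarks on the collapsing of torus fibered Calabi--Yau manifolds}, Bull. Lond. Math. Soc. 47 (2015), 1021--1027.

\bibitem{Hen} P. Henrici, \emph{Bounds for iterates, inverses, spectral variation and fields of values of non-normal matrices}, Numer. Math. 4 (1962), 24--40.

\bibitem{Hit} N. J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987), 59--126.

\bibitem{Mo1} T. Mochizuki, \emph{Asymptotic behaviour and the Nahm transform of doubly periodic instantons with square integrable curvature}, Geom. Topol. 18 (2014), 2823--2949.

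\bibitem{Mo2} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016), 1021--1073.

\bibitem{Nis} T. Nishinou, \emph{Convergence of Hermitian--Yang--Mills connections on K\"ahler surfaces and mirror symmetry}, arXiv:math/0301324.

\bibitem{SS} N. Sagman and P. Smillie, \emph{Local asymptotics for Hitchin's equations and high energy harmonic maps}, arXiv:2502.01395.

\bibitem{Si} C. T. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996), 243--259.

\bibitem{To} V. Tosatti, \emph{Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. 84 (2010), 427--453.

\bibitem{U} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982), 31--42.

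\bibitem{We1} K. Wehrheim, \emph{Energy identity for anti-self-dual instantons on $\C\times\Sigma$}, Math. Res. Lett. 13 (2006), 161--166.

\bibitem{We2} K. Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society, 2004.

\end{thebibliography}

\end{document}
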